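\documentclass{amsart}
\usepackage{amssymb}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\PP}{\mathsf{P}}
\newcommand{\EE}{\mathsf{E}}
\newcommand{\MM}{\mathsf{M}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\deff}{\stackrel{\rm def}{=}}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\capa}{Cap}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Ex}{Ex}
\DeclareMathOperator{\Bu}{Bu}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title[The intrinsic diameter of branched polymers]{A power law gap between
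the intrinsic and the Euclidean diameter of three-dimensional branched
polymers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, with probability tending to one, a random branched polymer
made of $n$ hard spheres in $\R^3$ contains a path of at least
$n^{1/2+\varepsilon}$ bonds. Its Euclidean diameter is known to be of order
$n^{1/2}$, which is also the intrinsic diameter of a tree without
interaction. Thus the excluded volume changes the exponent of the
underlying tree, as predicted in the physics literature.

We count bonds through the surface area of the region which one polymer
excludes for another. A flux identity shows that this surface is rough on
every scale.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and Results}

\subsection{Introduction}

A branched polymer is a cluster of $n$ non-overlapping balls whose contacts
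form a tree. Its size can be measured in two ways. The Euclidean diameter is
expected to grow like a power $n^{\nu}$. The \emph{intrinsic diameter}, also
called combinatorial or chemical diameter, is the number of bonds in a
longest path of the tree, and is expected to grow like a power $n^{\zeta}$.
If the balls are allowed to overlap, the tree is a uniform labelled tree,
and $\zeta=1/2$, $\nu=1/4$. In low dimensions the excluded volume is not a
small perturbation, and it should change both exponents.

For the Euclidean size in three dimensions this is well understood. Parisi
and Sourlas \cite{PS} predicted $\nu=1/2$ by dimensional reduction. Brydges
and Imbrie \cite{BIa,BIb} proved the reduction for the hard sphere model and
computed the volume of its configuration space. Kenyon and Winkler \cite{KW}
found an elementary proof, and showed that the projection of the polymer to
a line has the same law as the set of heights in a uniform labelled tree with
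random edge lengths. It follows that the Euclidean diameter is of order
$n^{1/2}$, and hence that $\zeta\ge1/2$.

The projection theorem suggests that $\zeta=1/2$, so that the paths of the
polymer would be essentially straight. Indeed, the preprint of \cite{KW}
asserts the order $n^{1/2}$ for the expected combinatorial diameter as well.
The proof given there treats the projection, however, and this carries no
information on which balls touch. The evidence from physics points the other
way. Simulations of lattice models, going back to Havlin et al.\
\cite{HDMSW} and to Janse van Rensburg and Madras \cite{JM}, give values of
$\zeta$ near $0.65$, and the Flory theory of Gutin, Grosberg and Shakhnovich
\cite{GGS} gives $9/13$. To our knowledge, no lower bound of larger order
than $n^{1/2}$ has been proved.

In this paper we decide the question: the intrinsic diameter exceeds
$n^{1/2}$ by a power of $n$. The general principle that roughness on all
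scales raises a dimension is familiar from the work of Aizenman and Burchard
\cite{AB} on shortest paths in percolation. Their argument needs approximate
independence between distant regions, which is not known for polymers. Local
modifications in the manner of Kesten's pattern theorem \cite{Ke} are
available, but their cost grows with the size of the modified region. Our
main tool is a way of attaching a branch of any size $r$ at a cost which does
not depend on $r$.

\subsection{The Objects of the Polymer Model}

A \emph{polymer} is a finite tree $\Gamma$ whose vertices, the
\emph{monomers}, are points of $\R^3$, such that adjacent monomers have
distance $1$ and all other pairs have distance greater than $1$. We identify
$\Gamma$ with its set of monomers. We write $\abs{\Gamma}$ for their number,
$[\Gamma]$ for the union of the monomers and the straight bonds, and
\[
\ell(\Gamma)\deff\text{the number of bonds in a longest path of }\Gamma .
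\]

A polymer with monomers labelled $1,\dots,n$ and with the first monomer at
the origin is described by a labelled tree and $n-1$ unit vectors. We use the
counting measure for the tree and the surface measure for each vector. By
\cite{BIa,KW}, the polymers have total measure $n^{n-1}(2\pi)^{n-1}$. Let
$P_n$ be the normalized measure and $E_n$ its expectation. It is invariant
under all orthogonal maps.

\begin{thm}\label{thm-main}
There are constants $\varepsilon>0$ and $K<\infty$ such that for all $n$,
\begin{equation}\label{main}
P_n\bigl(\ell(\Gamma)\le n^{1/2+\varepsilon}\bigr)\le K n^{-\varepsilon}.
\end{equation}
\end{thm}

In particular $E_n\,\ell(\Gamma)$ is not of order $n^{1/2}$. Together with
Lemma \ref{lem-exact}(a), the theorem also gives
$\ell(\Gamma)\ge(\diam\Gamma)^{1+\varepsilon}$ with probability tending to
one. The value of $\varepsilon$ which the proof produces is far below the
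numerical one, and we do not show that the exponent $\zeta$ exists.

For most of the paper it is convenient to let $n$ vary. We put
\[
w_n\deff\frac{n^{n-1}\mathrm{e}^{-n}}{n!},\qquad
\PP\deff\sum_{n=1}^\infty w_nP_n .
\]
The weights $w_n$ are of order $n^{-3/2}$ and sum to one. The expectation
under $\PP$ is denoted by $\EE$. By $\MM$ we denote the translation invariant
measure obtained as the image of $\PP(d\Gamma)\,dx$ under
$(\Gamma,x)\mapsto\Gamma+x$.

The \emph{height} of $x\in\R^3$ is its coordinate $x_3$, and $e_1,e_2,e_3$ is
the standard basis. We write $\BB(s)$ for the closed ball of radius $s$ about
the origin, $F^\rho$ for the open $\rho$-neighbourhood of a set $F$, and
$\sigma$ for surface area. Sums and differences of sets are Minkowski sums
and differences. For a finite set $Y$ we define the capacity
\[
\capa Y\deff\max_{\mu}\frac1{I(\mu)},\qquad
I(\mu)\deff\sum_{x,y}\frac{\mu(x)\mu(y)}{1+\abs{x-y}},
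\]
where $\mu$ runs through the probability measures on $Y$, and
$\capa\emptyset\deff0$. The capacity increases with $Y$ and is at most
$1+\diam Y$. The letters $c$ and $K$ stand for positive absolute constants,
which need not be the same at each occurrence.

\subsection{Strategy of the Proof}

If we remove a bond, a polymer falls into two parts, which we call
\emph{branches}. Conversely, two polymers $A$ and $C+v$ can be joined by a
bond when $v$ lies on the boundary of the \emph{excluded region}
\[
X(A,C)\deff(A-C)^1 .
\]
So bonds are counted by surface area. The mean number of bonds which divide a
polymer of size $n$ into two comparable parts is about
$n^{-1/2}$ times the mean of $\sigma(\partial X(A,C))$, for independent $A$
and $C$ of size of order $n$. A smooth surface would have area of order $n$.
We have to gain a power of $n$ over this.

The surface has a bump of size $r$ where a protruding part of $A$ faces a
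protruding part of $C$. We would like to create such parts by attaching
branches of diameter about $r$. The difficulty is that the resulting polymer
does not tell us where the branch was attached. The number of possible places
is an intrinsic length, and thus the very quantity we do not know.

We avoid it by counting each bond with the weight $\omega\cdot e$, where
$\omega$ is the bond vector and $e$ is a fixed direction. Along a path these
weights add up to a Euclidean displacement. On $\partial X$ they give the
flux of a constant vector field, which is the area of a section or a
projection of $X$. Neither quantity feels the microscopic roughness. The
branches of diameter about $r$ have $\PP$-measure of order $r^{-1}$, the flux
is of order $r^2$, and the displacement is of order $r$, so the powers of $r$
cancel. An exact relation between one polymer and two mutually avoiding ones
appears already in the Ward identity of Brydges and Imbrie \cite{BIb}. The
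identity we need is elementary, and is proved in section \ref{sec-cut}.

In section \ref{sec-peak} we use it to raise a peak on an exposed part of a
polymer. In section \ref{sec-area} we show that the resulting bumps multiply
the mean area by a constant greater than one from each scale to the next. We
only use scales $r\le n^{1/4}$, so that $O(n^{1/2})$ monomers are added
altogether. Therefore the whole argument can be carried out among polymers of
small intrinsic diameter. These have few bonds at which they can be cut into
comparable parts, so they must be rare. This is shown in section
\ref{sec-appl}. The facts we take from the exact solution are collected in
appendix \ref{app-exact}, and two geometric facts in appendix \ref{app-geo}.

\section{Cutting a Bond}\label{sec-cut}

\subsection{The Cutting Formula}

For a branch $C$ of $\Gamma$, let $\omega(C)$ be the unit vector along the
bond which joins $\Gamma\setminus C$ to $C$, directed towards $C$. Let
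$\mathbf n(v)$ be the outer normal of $X(A,C)$ at $v$.

\begin{lem}\label{lem-cut}
For every measurable $f\ge0$,
\begin{multline}\label{cut}
\int\MM(d\Gamma)\sum_{C\text{ branch of }\Gamma}
f\bigl(\Gamma\setminus C,C,\omega(C)\bigr)\\
=\frac1{2\pi}\int\MM(dA)\int\PP(dC)\int_{\partial X(A,C)}
f\bigl(A,C+v,\mathbf n(v)\bigr)\,\sigma(dv).
\end{multline}
If $f$ is invariant under joint translations of its first two arguments, the
same holds with $\PP$ in place of $\MM$.
\end{lem}

\begin{proof}
A labelled polymer of size $n$ with a distinguished branch of size $k$ is
specified by the set of labels of the branch, a polymer $A$ on the other
labels, a polymer $C$ up to translation, monomers $x\in A$ and $y\in C$, and
a unit vector $\omega$. The branch is $C+v$ with $v=x-y+\omega$. By rotation
invariance, the $k(n-k)$ differences $x-y$ are almost surely distinct. The
only remaining constraint is that $v$ lies outside the closed unit balls
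about the other differences. Hence, up to a null set, $v$ runs exactly once
through $\partial X(A,C)$, with $\omega=\mathbf n(v)$ and
$d\omega=\sigma(dv)$.

The measure $w_nP_n$ has density
$z_n\deff\mathrm{e}^{-n}(2\pi)^{1-n}/n!$ with respect to the measure on
labelled polymers. The lemma follows from
$\binom nk z_n=z_kz_{n-k}/(2\pi)$.
\end{proof}

\subsection{Flux and Insertion}

A \emph{rule} consists of a unit vector $e$ and a measurable set $\cR$ of
pairs $(A,C)$ of polymers. A branch $C$ of $\Gamma$ is \emph{admissible} if
$(\Gamma\setminus C,C)\in\cR$. We put
\[
V(A,C)\deff\{v\in\R^3:(A,C+v)\in\cR\},
\]
orient the lines parallel to $e$ in the direction of $e$, and require the
following for almost all $(A,C)$. Almost every such line which meets $V(A,C)$
meets it in an interval. The lower end of the interval is finite and not on
$\partial X(A,C)$. The upper end is at infinity or outside the closure of
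$X(A,C)$.

Identifying the lines with the points of the plane $e^\perp$, we define the
\emph{flux}
\[
\Phi(A,C)\deff\text{the area of the set of lines whose lower end lies in }
X(A,C).
\]
In all our rules the sizes of $A$ and $C$ are bounded, and either $A$ has to
meet a fixed ball or the rule is translation invariant. In the second case we
use $\PP$ in place of $\MM$. So all integrals below converge absolutely.

If $C_*\subset C^*$ are branches of $\Gamma$, the set of all branches $C$
with $C_*\subset C\subset C^*$ is called a \emph{run}.

\begin{prop}\label{prop-flux}
For every rule,
\begin{equation}\label{flux}
\int\MM(d\Gamma)\sum_{C\text{ admissible}}\omega(C)\cdot e
=\frac1{2\pi}\int\MM(dA)\int\PP(dC)\,\Phi(A,C).
\end{equation}
Suppose that the admissible branches of almost every polymer form at most two
runs and have diameter at most $s$, where $s\ge1$. Then
\begin{equation}\label{insert}
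\MM(\Gamma\text{ has an admissible branch})
\ge\frac1{8\pi s}\int\MM(dA)\int\PP(dC)\,\Phi(A,C).
\end{equation}
\end{prop}

\begin{proof}
We apply \eqref{cut} to the positive and negative parts of
$1_{\cR}\,\omega\cdot e$. The inner integral on the right is
$\int_{\partial X\cap V}\mathbf n\cdot e\,d\sigma$. After projection to
$e^\perp$, this is the integral over all lines of the number of exits from
$X$ minus the number of entrances into $X$ which the line makes within $V$.
The difference is $1$ if the lower end lies in $X$, and $0$ otherwise. This
proves \eqref{flux}.

The branches of a run are cut off by the consecutive bonds of the path from
$\Gamma\setminus C^*$ to $C_*$. Their vectors $\omega(C)$ therefore have a
sum of length at most $1+\diam C^*\le2s$. So the sum in \eqref{flux} is at
most $4s$, and \eqref{insert} follows.
\end{proof}

To check the hypothesis on runs we use that two branches of a tree are
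nested, or disjoint, or cover the tree. In particular, two intersecting
branches which each contain at most half of the monomers are nested.

\section{Local Insertion of Peaks}\label{sec-peak}

In this section and the next, $N$ and $D$ are positive parameters, and no
constant depends on them. For $t\ge0$ let
\[
\cC_t\deff\bigl\{\Gamma:\ N\le\abs\Gamma\le\tfrac54N+t,\ \
\ell(\Gamma)\le D+t\bigr\}.
\]
Attaching a branch of at most $k$ monomers to an element of $\cC_t$ gives an
element of $\cC_{t+k}$.

The following definitions contain absolute constants $M\ge1000$ and
$\eta_1,\eta_2,\eta_3>0$, which are fixed in the proofs below. Let $r$ be a
scale. For a polymer which meets $\BB(Mr)$ we put
\[
\tau(\Gamma)\deff\max\{x_3:x\in\Gamma\cap\BB(Mr)\},\qquad
\Gamma^\wedge\deff\{x\in\Gamma\cap\BB(Mr):x_3\ge\tau(\Gamma)-r\}.
\]
Among these polymers we consider the events
\begin{align*}
\cD_0&\deff\{\tau(\Gamma)\le2r,\ \ \Gamma\cap\BB(r)\neq\emptyset\},\\
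\cD_1&\deff\{\tau(\Gamma)\le40r,\ \
\capa(\Gamma\cap\BB(40r))\ge\eta_1r\},\\
\cD_2&\deff\{\tau(\Gamma)\ge40r,\ \ \capa\Gamma^\wedge\ge\eta_2r\},\\
\cD_2(Y)&\deff\cD_2\cap\{\vol\,(\Gamma^\wedge+Y)^1\ge\eta_3r^3\},
\end{align*}
where $Y$ is a finite set. An event is called \emph{exterior} if it depends
only on the set $\Gamma\setminus\BB(Mr)$. The aim of this section is the
following result.

\begin{prop}\label{prop-peak}
There are constants $M,\eta_1,\eta_2,\eta_3,r_0$ and $c$ with the following
property. Let $r_0\le r\le N^{1/4}$ and $t\ge0$, let $\cH$ be an exterior
event, and let $\capa Y\ge\eta_2r$. Then
\[
\MM\bigl(\cD_2(Y)\cap\cH\cap\cC_{t+Mr^2}\bigr)
\ge c\,\MM\bigl(\cD_0\cap\cH\cap\cC_t\bigr).
\]
\end{prop}

We take $r_0$ so large that $N\ge r^4>(2Mr+1)^3$. Then no polymer of $\cC_t$
fits into $\BB(Mr)$, and a branch of at most $Mr^2$ monomers attached to it
holds less than half of all monomers.

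Near the origin a polymer of $\cD_0$ might be a bare line, and the volume
which a line excludes is too small for our purpose. So we proceed in two
steps. First we thicken the polymer, then we raise the peak.

\begin{lem}\label{lem-thick}
There is an $\eta_1>0$, not depending on $M$, such that under the assumptions
of the proposition,
\[
\MM\bigl(\cD_1\cap\cH\cap\cC_{t+r^2}\bigr)
\ge c\,\MM\bigl(\cD_0\cap\cH\cap\cC_t\bigr).
\]
\end{lem}

\begin{lem}\label{lem-raise}
There are $M,\eta_2,\eta_3$ such that under the assumptions of the
proposition,
\[
\MM\bigl(\cD_2(Y)\cap\cH\cap\cC_{t+Mr^2/10}\bigr)
\ge c\,\MM\bigl(\cD_1\cap\cH\cap\cC_t\bigr).
\]
\end{lem}

\begin{proof}[Proof of Lemma \ref{lem-thick}]
Call a polymer $C$ \emph{thick} if $\abs C\le r^2$, $\diam C\le r$ and
$\capa C\ge\eta_1r$. By Lemma \ref{lem-exact}(a) and (c) we can choose a
small $\theta>0$, and then $\eta_1$, such that $P_k(\text{thick})\ge1/2$ for
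$\theta r^2\le k\le2\theta r^2$. Hence
\begin{equation}\label{thick}
\PP(C\text{ is thick})\ge c/r .
\end{equation}

For a polymer $A$, let $\alpha(A)$ be the union of those bonds which have
both ends in the shell $\{3r\le\abs x\le5r\}$ and lie on a path of $A$ from
$\BB(r)$ to the complement of $\BB(Mr)$. If $A\in\cD_0\cap\cC_t$, there is
such a path, and so $\alpha(A)$ contains a polygonal path whose endpoints
differ by a vector $u$ with $\abs u\ge2r-2\ge r$.

Let $e$ be one of the two vectors $e_\pm\deff(e_3\pm e_1)/\sqrt2$. We define
$\cR$ by the conditions
\begin{itemize}
\item[(i)] $A\in(\cD_0\setminus\cD_1)\cap\cH\cap\cC_t$,
\item[(ii)] $C$ is thick,
\item[(iii)] $[C]$ meets $\alpha(A)+[0,30r]\,e$.
\end{itemize}
They imply $C\subset\BB(36r)$. So a polymer with an admissible branch belongs
to $\cD_1\cap\cH\cap\cC_{t+r^2}$.

\emph{The flux.} Assume (i) and (ii). Then
$V(A,C)=\alpha(A)-[C]+[0,30r]\,e$. The compact set $\alpha(A)-[C]$ has
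diameter at most $11r$, so the lines parallel to $e$ meet $V(A,C)$ in
intervals. Their lower ends lie in $\alpha(A)-[C]$, and hence in the open set
$X(A,C)$ by Lemma \ref{lem-geo}(a). At an upper end $v$, the polymer $C+v$
lies in $\BB(36r)$ at heights at least $30r/\sqrt2-6r\ge15r$. Since
$\tau(A)\le2r$, its distance from $A$ exceeds $1$. Thus we have a rule, and
$\Phi(A,C)$ is the area of the projection of $\alpha(A)-[C]$ along $e$.

By Lemma \ref{lem-geo}(b) this area is at least $\abs{\det(e,u,u')}$, where
$u'$ is a difference of two monomers of $C$ with
$\abs{u'}=\diam C\ge\eta_1r-1$. The average of the determinant's modulus over
all rotations of $C$ is $\abs{e\times u}\abs{u'}/2$. Thickness is rotation
invariant, so \eqref{thick} yields
\begin{equation}\label{flux1}
\int\PP(dC)\,\Phi(A,C)\ge c\,\abs{e\times u}.
\end{equation}

\emph{The runs.} Two admissible branches of $\Gamma$ cannot be disjoint.
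Otherwise the complement of one would contain the other, which has capacity
at least $\eta_1r$ and lies in $\BB(40r)$, contrary to (i). Hence the
admissible branches are nested. Let $C_*$ be the smallest and $C^*$ the
largest, and consider the branches $C$ between them. Each single requirement
in (i) and (ii) is monotone in $C$, so all of them hold for
$(\Gamma\setminus C,C)$.

If $C^*\setminus C$ does not meet $\BB(r)$, then
$\alpha(\Gamma\setminus C)=\alpha(\Gamma\setminus C^*)$, because the paths in
the definition are the same. If it does, then $C^*\subset\BB(2r)$, so that no
bond with an end in $C^*$ lies in the shell. The part outside $C^*$ of a path
leaving $C^*$ does not depend on its starting point, and we obtain
$\alpha(\Gamma\setminus C)=\alpha(\Gamma)$. These two cases divide the
branches between $C_*$ and $C^*$ into at most two runs. Within each of them,
(iii) passes from a branch to the larger ones. So the admissible branches
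form at most two runs.

We now apply \eqref{insert} with $s=r$ for $e_+$ and for $e_-$, and add the
results. Since $\abs{e_+\times u}+\abs{e_-\times u}\ge\abs u\ge r$,
\eqref{flux1} gives
\[
\MM\bigl(\cD_1\cap\cH\cap\cC_{t+r^2}\bigr)
\ge c\,\MM\bigl((\cD_0\setminus\cD_1)\cap\cH\cap\cC_t\bigr).
\]
The remaining set $\cD_0\cap\cD_1\cap\cH\cap\cC_t$ is contained in the event
on the left.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem-raise}]
We discard the null set of polymers having two monomers of equal height. Let
$p(C)$ be the highest monomer of $C$. Let $C^+$ and $C^-$ be the sets of
monomers whose height is within $r$ of the largest and of the smallest height
in $C$, respectively. For $A\in\cD_1$ put $A'\deff A\cap\BB(40r)$.

With $c_0$ from Lemma \ref{lem-exact}, let $q\deff(100/c_0)^2$, and consider
sizes $qr^2\le k\le2qr^2$. That lemma allows us to choose
$M_0\ge\max(2q,100)$, $\theta$, $\eta_2$, $\eta_3$ and $c$, in this order,
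such that for large $r$ each of the following five events has
$P_k$-probability at least $9/10$:
\begin{enumerate}
\item $\diam C\le M_0r$;
\item the heights of $C$ span at least $100r$, and
$\abs{C^+},\abs{C^-}\ge\theta k$;
\item $\capa Z\ge\eta_2r$ for all $Z\subset C$ with $\abs Z\ge\theta k$;
\item $\vol\,(Z+Y)^1\ge\eta_3r^3$ for all these $Z$;
\item $\vol\,(A'-Z)^1\ge cr^3$ for all these $Z$.
\end{enumerate}
Here we used $\capa Y\ge\eta_2r$ in (4), and $\capa(-A')\ge\eta_1r$ in (5).
The set of $C$ which have such a size and satisfy (1)--(5) has $\PP$-measure
at least $c/r$. We fix $M\deff10M_0$.

For $50r\le\lambda\le2M_0r$ consider the cylinder
\[
Q_\lambda\deff\{x:\ x_1^2+x_2^2\le(2M_0r)^2,\ \ \lambda\le x_3\le3M_0r\}.
\]
We take $e=e_3$ and define $\cR_\lambda$ by
\begin{itemize}
\item[(i)] $A\in\cD_1\cap\cH\cap\cC_t$,
\item[(ii)] $\abs C\le M_0r^2$, $\diam C\le M_0r$, $\capa C^+\ge\eta_2r$ and
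$\vol\,(C^++Y)^1\ge\eta_3r^3$,
\item[(iii)] $p(C)\in Q_\lambda$.
\end{itemize}
These conditions imply $C\subset\BB(5M_0r)$. If $C$ is an admissible branch
of $\Gamma$, then $p(C)$ is the highest monomer of $\Gamma\cap\BB(Mr)$ and
$\Gamma^\wedge=C^+$. Therefore
$\Gamma\in\cD_2(Y)\cap\cH\cap\cC_{t+M_0r^2}$.

\emph{The runs.} All admissible branches of $\Gamma$ have the same highest
monomer, so they are nested. A branch between two of them also has this
highest monomer, and then each requirement in (i) and (ii) is monotone. Hence
there is at most one run.

\emph{The flux.} Under (i) and (ii) we have $V(A,C)=Q_\lambda-p(C)$. If
$p(C)+v$ lies in the upper face of $Q_\lambda$, then $C+v$ lies in
$\BB(5M_0r)$ at heights at least $2M_0r$, and its distance from $A$ exceeds
$1$. A plane meets $\partial X(A,C)$ in a set of area zero. So we have a
rule, and its flux $\Phi_\lambda(A,C)$ is the area of the set of
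$v\in X(A,C)$ for which $p(C)+v$ lies in the lower face.

Let $C$ have one of the above sizes and satisfy (1)--(5), so that (ii) holds.
If $v\in(A'-C^-)^1$, then $v\in X(A,C)$, and $C^-+v$ meets $\BB(40r+1)$.
Consequently $p(C)+v$ has norm at most $M_0r+40r+1\le2M_0r$, and height at
least $99r-40r-1\ge50r$. By (5),
\[
\int_{50r}^{2M_0r}\Phi_\lambda(A,C)\,d\lambda\ge\vol\,(A'-C^-)^1\ge cr^3 .
\]
We integrate \eqref{insert}, with $s=M_0r$, over $\lambda$ and obtain
\[
2M_0r\;\MM\bigl(\cD_2(Y)\cap\cH\cap\cC_{t+M_0r^2}\bigr)
\ge\frac{1}{8\pi M_0r}\cdot\frac cr\cdot r^3\;
\MM\bigl(\cD_1\cap\cH\cap\cC_t\bigr).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-peak}]
Apply Lemma \ref{lem-thick}, and then Lemma \ref{lem-raise} with $t+r^2$ in
place of $t$.
\end{proof}

\section{Growth of the Surface Area}\label{sec-area}

From now on the constants of Proposition \ref{prop-peak} are fixed. As $\PP$
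is invariant under $\Gamma\mapsto-\Gamma$, we may work with sums of polymers
instead of differences. For a function $g$ of a finite set we write
\[
\langle g(F)\rangle_t\deff\int_{\cC_t}\int_{\cC_t}g(A+B)\,\PP(dA)\,\PP(dB),
\qquad
S(\rho,t)\deff\bigl\langle\sigma(\partial F^\rho)\bigr\rangle_t .
\]

\begin{prop}\label{prop-area}
There is a $\gamma\in(0,1]$ such that for all large $N$ and all $D$,
\[
S\bigl(1,\sqrt N\bigr)\ge c\,N^{\gamma}\,
\bigl(\EE[\diam\Gamma;\,\cC_0]\bigr)^2 .
\]
\end{prop}

For the proof we attach two sets to a finite set $F$ and a scale $r$. A point
$p$ is \emph{exposed in the direction $e$} if it lies within distance $r/2$
of $F$ and
\[
(x-p)\cdot e\le r\qquad\text{for all $x\in F$ with }\abs{x-p}\le10Mr .
\]
Let $\Ex_r(F)$ be the set of points exposed in the direction $e_3$. A point
$p$ is a \emph{bump} if the set
\[
G_p\deff\bigl\{x\in F^1:\ \abs{x-p}\le3Mr,\ \text{neither of }
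x\pm5Mr\,e_1\text{ lies in }F^{10r}\bigr\}
\]
has volume at least $\eta_3r^3$. Let $\Bu_r(F)$ be the set of bumps. Finally
put
\[
L\deff1000M^2,\qquad\Lambda\deff\max(2L,r_0),\qquad r_j\deff\Lambda^j .
\]
The next three lemmas lead from area to exposed points, from exposed points
to bumps, and from bumps back to area on a finer scale.

\begin{lem}\label{lem-exposed}
For all $r>0$ and $t\ge0$,
\[
\langle\vol\Ex_r(F)\rangle_t\ge c\int_{Lr}^{2Lr}S(\rho,t)\,d\rho .
\]
\end{lem}

\begin{proof}
Let $y$ have distance $\rho\in[Lr,2Lr]$ from $F$, let $x^*\in F$ be a nearest
point, and put $e^*\deff(y-x^*)/\rho$. Every $x\in F$ satisfies
$\abs{x-y}\ge\rho$, that is,
$(x-x^*)\cdot e^*\le\abs{x-x^*}^2/(2\rho)$. For $\abs{x-x^*}\le11Mr$ the
right-hand side is at most $r/4$. Hence $p$ is exposed in the direction $e$
whenever $\abs{p-x^*}\le r/2$ and $\abs{e-e^*}\le1/(44M)$. These pairs
$(p,e)$ have measure $cr^3$ and satisfy $\abs{p-y}\le3Lr$. By Fubini's
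theorem, the set of all pairs such that $p$ is exposed in the direction $e$
has measure at least
\[
c\,\vol\bigl(F^{2Lr}\setminus F^{Lr}\bigr)
=c\int_{Lr}^{2Lr}\sigma(\partial F^\rho)\,d\rho .
\]
After applying $\langle\,\cdot\,\rangle_t$, all directions contribute equally
by rotation invariance.
\end{proof}

\begin{lem}\label{lem-bump}
For $r_0\le r\le N^{1/4}$ and $t\ge0$,
\[
\langle\vol\Bu_r(F)\rangle_{t+Mr^2}\ge c\,\langle\vol\Ex_r(F)\rangle_t .
\]
\end{lem}

\begin{proof}
The measure $\MM\otimes\MM$ is the image of
$\PP(dA_0)\,\PP(dB_0)\,dz\,dp$ under
\[
A=A_0-z,\qquad B=B_0+z-p .
\]
With $F=A_0+B_0$ we have $A+B=F-p$. Let $\cW$ be the set of pairs $(A,B)$
such that
\begin{itemize}
\item $x_3\le2r$ for all $x\in A\cup B$ with $Mr<\abs x\le9Mr$,
\item $a_3+b_3\le r$ for all $a\in A\setminus\BB(Mr)$ and
$b\in B\setminus\BB(Mr)$ with $\abs{a+b}\le8Mr$.
\end{itemize}
When one of the two polymers is fixed, $\cW$ is an exterior event for the
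other.

Let $p\in\Ex_r(F)$, and choose $a_0\in A_0$ and $b_0\in B_0$ with
$\abs{a_0+b_0-p}\le r/2$. If $\abs{z-a_0}\le r/2$, then both $A$ and $B$ meet
$\BB(r)$. Moreover, all points of $(A+B)\cap\BB(10Mr)$ have height at most
$r$. Adding a monomer in $\BB(r)$ of the other polymer, we see that all
monomers of $A$ and $B$ in $\BB(9Mr)$ have height at most $2r$. Therefore
\begin{equation}\label{start}
\MM\otimes\MM\bigl((A,B)\in\cW,\ A,B\in\cD_0\cap\cC_t\bigr)
\ge cr^3\langle\vol\Ex_r(F)\rangle_t .
\end{equation}

We apply Proposition \ref{prop-peak} to $A$, with $B$ fixed and with an
arbitrary $Y$ of large capacity. Then we apply it to $B$, with $A\in\cD_2$
fixed and $Y=A^\wedge$. It follows that the lower bound in \eqref{start}
holds, with another constant, for the event
\begin{equation}\label{end}
(A,B)\in\cW,\qquad A\in\cD_2,\qquad B\in\cD_2(A^\wedge),\qquad
A,B\in\cC_{t+Mr^2}.
\end{equation}

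Assume \eqref{end}, and put $h\deff\tau(A)+\tau(B)$. If $a\in A$ and $b\in B$
do not both lie in $\BB(Mr)$, and if $\abs{a+b}\le8Mr$, then
\begin{equation}\label{low}
a_3+b_3\le h-38r .
\end{equation}
Indeed, if neither lies in $\BB(Mr)$, the sum is at most $r$, while
$h\ge80r$. If, say, only $a$ lies there, then $\abs b\le9Mr$, and so
$b_3\le2r\le\tau(B)-38r$.

The set $G\deff(A^\wedge+B^\wedge)^1$ has volume at least $\eta_3r^3$. It
lies in $\BB(2Mr+1)$, at heights at least $h-3r$. A point within distance
$10r$ of $G\pm5Mr\,e_1$ has norm in $(2Mr,8Mr]$ and height at least $h-13r$.
By \eqref{low} it does not belong to $A+B$. Thus $0\in\Bu_r(A+B)$, which
means that $p\in\Bu_r(F)$.

It remains to bound the set of possible $z$ when $A_0$, $B_0$ and $p$ are
given. Among the pairs with $\abs{a_0+b_0-p}\le8Mr$, choose one whose sum has
the largest height. This choice does not involve $z$. If \eqref{end} holds,
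the largest height in $(A+B)\cap\BB(8Mr)$ is at least $h$, and \eqref{low}
forces $\abs{a_0-z}\le Mr$. So the event \eqref{end} has measure at most
$Kr^3\langle\vol\Bu_r(F)\rangle_{t+Mr^2}$.
\end{proof}

\begin{lem}\label{lem-sum}
Let $F$ be a finite set, $m\ge1$ and $1\le\rho\le r_m$. Then
\[
\sigma(\partial F^\rho)\ge c\sum_{j\ge m}r_j^{-1}\vol\Bu_{r_j}(F).
\]
\end{lem}

\begin{proof}
Let $\phi_j$ be the uniform probability density on $\BB(10Mr_j)$. Define
$u_m\deff1_{F^\rho}$ and $u_{j+1}\deff u_j*\phi_j$ for $j\ge m$. By the
choice of $\Lambda$, the function $u_j$ is the convolution of $u_m$ with a
probability measure supported in $\BB(r_j)$. The derivative
$\chi_j\deff\partial_1u_j$ is a finite signed measure. In the total variation
norm we have $\norm{\chi_m}\le\sigma(\partial F^\rho)$ and, because
$\chi_{j+1}=\chi_j^+*\phi_j-\chi_j^-*\phi_j$,
\begin{equation}\label{loss}
\norm{\chi_j}-\norm{\chi_{j+1}}
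=2\int\min\bigl(\chi_j^+*\phi_j(p),\,\chi_j^-*\phi_j(p)\bigr)\,dp .
\end{equation}

Let $p\in\Bu_{r_j}(F)$ and $G\deff G_p+\BB(r_j)$. Since $G_p\subset F^\rho$,
we have $\int_Gu_j\ge\eta_3r_j^3$. The sets $G\pm5Mr_je_1$ have distance at
least $9r_j$ from $F$, so $u_j$ vanishes on them. Hence
\[
\eta_3r_j^3\le\int_G\bigl(u_j(x)-u_j(x-5Mr_je_1)\bigr)\,dx
=\int_0^{5Mr_j}\chi_j(G-se_1)\,ds
\le5Mr_j\,\chi_j^+\bigl(p+\BB(9Mr_j)\bigr).
\]
The opposite shift gives the same bound for $\chi_j^-$. So the integrand in
\eqref{loss} is at least $c/r_j$ on $\Bu_{r_j}(F)$. The lemma follows on
summing \eqref{loss} over $j$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-area}]
Let $J$ be the largest integer with $2Mr_J^2\le\sqrt N$. Then
$r_J\le N^{1/4}$, and $J\ge c\log N$ for large $N$. For $1\le j\le J+1$ put
\[
t_j\deff M\sum_{i=j}^Jr_i^2,\qquad
s_j\deff\inf_{1\le\rho\le r_j}S(\rho,t_j),
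\]
so that $t_{J+1}=0$ and $t_1\le\sqrt N$. Let $m\le J$. We use Lemmas
\ref{lem-sum}, \ref{lem-bump} and \ref{lem-exposed} in turn, together with
$\cC_{t_j}\subset\cC_{t_m}$ for $j\ge m$ and $2Lr_j\le r_{j+1}$. This gives
\[
s_m\ge c\sum_{j=m}^Jr_j^{-1}\langle\vol\Bu_{r_j}(F)\rangle_{t_j}
\ge c\sum_{j=m}^Jr_j^{-1}\langle\vol\Ex_{r_j}(F)\rangle_{t_{j+1}}
\ge c_1\sum_{j=m+1}^{J+1}s_j
\]
with an absolute constant $c_1>0$. So the tail sums $\sum_{j\ge m}s_j$ grow
by at least the factor $1+c_1$ when $m$ decreases by one, and
\[
S\bigl(1,\sqrt N\bigr)\ge s_1\ge c_1(1+c_1)^{J-1}s_{J+1}
\ge cN^\gamma s_{J+1}.
\]

Let $u$ and $u'$ be differences of monomers which realize the diameters of
$A$ and $B$. For $\rho\ge1$ the set $(A+B)^\rho$ contains $[A]+[B]$, and its
surface area is at least the area of its projection along $e_3$. By Lemma
\ref{lem-geo} this is at least $\abs{\det(e_3,u,u')}$. Averaging over
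independent rotations of $A$ and $B$, we find
$s_{J+1}\ge c\,(\EE[\diam\Gamma;\cC_0])^2$.
\end{proof}

\section{Application to the Intrinsic Diameter}\label{sec-appl}

\subsection{Polymers of Variable Size}

We first compare Proposition \ref{prop-area} with the number of bonds which
are available in a polymer of small intrinsic diameter.

\begin{lem}\label{lem-average}
For all large $N$ and all $D\le N^{(1+\gamma)/2}$,
\[
\PP\bigl(\abs\Gamma\ge N,\ \ell(\Gamma)\le D\bigr)\le KN^{-1/2-\gamma/8}.
\]
\end{lem}

\begin{proof}
By Lemma \ref{lem-cut},
\[
S\bigl(1,\sqrt N\bigr)=2\pi\,\EE\Bigl[\#\bigl\{\text{branches }C:\
C\in\cC_{\sqrt N},\ \Gamma\setminus C\in\cC_{\sqrt N}\bigr\}\Bigr].
\]
If there is such a branch, then $2N\le\abs\Gamma<3N$ and
$\ell(\Gamma)\le2(D+\sqrt N)+1$. The bonds with at least $N$ monomers on
either side form a subtree. It is a path, since three leaves would give three
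disjoint branches of at least $N$ monomers. So at most $2\ell(\Gamma)$
branches are counted. As $\PP(\abs\Gamma\ge2N)\le KN^{-1/2}$, we obtain
$S(1,\sqrt N)\le KN^{\gamma/2}$. Proposition \ref{prop-area} now yields
\[
\EE[\diam\Gamma;\,\cC_0]\le KN^{-\gamma/4}.
\]
We split $\cC_0$ according to whether the diameter exceeds
$N^{1/2-\gamma/8}$. Markov's inequality on one part and Lemma
\ref{lem-exact}(b) on the other give $\PP(\cC_0)\le KN^{-1/2-\gamma/8}$.
Finally we replace $N$ by $(5/4)^iN$ and sum over $i\ge0$.
\end{proof}

\subsection{Polymers of Fixed Size}

A polymer of size $n$ has branches of many different sizes, and they inherit
a small intrinsic diameter. One more use of the flux identity turns this
observation into a bound for each $n$.

\begin{proof}[Proof of Theorem \ref{thm-main}]
We may assume that $n$ is large. Put
\[
\varepsilon\deff\gamma/100,\qquad D\deff n^{1/2+\varepsilon},\qquad
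N\deff n^{1-8\varepsilon}.
\]
Since $\varepsilon\le1/100$, we have $D\le N^{(1+\gamma)/2}$, and Lemma
\ref{lem-average} gives
\begin{equation}\label{rare}
\sum_{k\ge N}w_kP_k(\ell\le D)\le Kn^{-1/2-7\varepsilon}.
\end{equation}

Consider the translation invariant rule with $e=e_3$ which requires that
$\abs A+\abs C=n$, $N\le\abs C\le n/2$ and $\ell(C)\le D$, and that the
largest height in $C$ exceeds the largest height in $A$. The set $V(A,C)$ is
empty or a half-space. The flux is then the area of a horizontal section of
$X(A,C)$, and so at most $K(\diam A+\diam C+2)^2$. For $k\le n/2$ we have
$w_{n-k}\le Kw_n$. Hence \eqref{flux}, Lemma \ref{lem-exact}(a) and
\eqref{rare} show that
\begin{equation}\label{upper}
E_n\sum_{C\text{ admissible}}\omega(C)\cdot e_3
\le K\sum_{N\le k\le n/2}w_k\bigl(n\log n\;P_k(\ell\le D)+1\bigr)
\le Kn^{1/2-3\varepsilon}.
\end{equation}

To bound the sum from below we need the quantity
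\[
\Delta\deff1+\max\{\diam C:\ C\text{ a branch of }\Gamma,\ \abs C<N\}.
\]
Because $\sigma(\partial X(A,C))\le4\pi\abs A\abs C$, Lemmas \ref{lem-cut}
and \ref{lem-exact}(a) imply that
$P_n(\Delta\ge1+s)\le Kn^2\exp(-s^2/(KN))$. Thus
\begin{equation}\label{Delta}
E_n\Delta\le K\sqrt{N\log n}\le Kn^{1/2-3\varepsilon}.
\end{equation}

Recall that a centroid of a tree with $n$ vertices is a vertex whose removal
leaves components of size at most $n/2$. There is either one centroid or two
adjacent ones. Let $o$ be the position of the centroid, or the midpoint of
the two, and let $p$ be the highest monomer of $\Gamma$. The branches which
contain $p$ and have size at most $n/2$ form a chain
$C_1\supset\dots\supset C_q$. They are cut off by the bonds of a path
$y_0,y_1,\dots,y_q=p$ which starts at a centroid. (The case $q=0$ is
possible.)

Let $h$ be the number of those $C_i$ with $\abs{C_i}\ge N$, so that
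$\abs{y_h-p}\le\Delta$. The admissible branches are the $C_i$ with
$g<i\le h$, for some $g\in\{0,\dots,h\}$, and $g=0$ if $\ell(\Gamma)\le D$.
As $(p-y_g)\cdot e_3\ge0$ in any case,
\[
\sum_{C\text{ admissible}}\omega(C)\cdot e_3=(y_h-y_g)\cdot e_3
\ge1_{\{\ell(\Gamma)\le D\}}\,(p-o)\cdot e_3-1-\Delta .
\]
The average of $(p-o)\cdot e_3$ over all rotations of $\Gamma$ is half the
mean width of $\Gamma$, which is at least $(\diam\Gamma)/4$. Together with
\eqref{upper} and \eqref{Delta} this gives
\[
E_n[\diam\Gamma;\ \ell(\Gamma)\le D]\le Kn^{1/2-3\varepsilon}.
\]
We split according to whether the diameter exceeds $n^{1/2-\varepsilon}$. By
Markov's inequality and Lemma \ref{lem-exact}(b),
$P_n(\ell(\Gamma)\le D)\le Kn^{-2\varepsilon}+Kn^{-\varepsilon}$, and
\eqref{main} is proved.
\end{proof}

\appendix
\section{Consequences of the Exact Solution}\label{app-exact}

Let $T_n$ be a uniform tree on $\{1,\dots,n\}$, rooted at $1$. Give its edges
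independent lengths, uniform on $[0,1]$, and let $H_i$ be the length of the
path from the root to $i$. We use the following published results.
\begin{itemize}
\item (Kenyon and Winkler \cite{KW}.) Under $P_n$, the heights of the
monomers, shifted so that the smallest is $0$ and arranged in increasing
order, have the law of the increasing rearrangement of $H_1,\dots,H_n$.
\item (Addario-Berry, Devroye and Janson \cite{ADJ}.) The probability that
$T_n$ has a vertex at graph distance at least $s$ from the root is at most
$K\exp(-s^2/(Kn))$.
\item (Aldous \cite{Al}; see also \cite{LG}.) List the vertices of $T_n$ in
depth-first order. With time scaled by $n$ and distance by $\sqrt n$, the
sequence of their graph distances from the root converges in law, in the
uniform topology, to twice a normalized Brownian excursion.
\end{itemize}
The last two are stated there for conditioned Galton--Watson trees, of which
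$T_n$ is the Poisson case. Parts (c) and (d) below are obtained by the
classical second moment method of potential theory.

\begin{lem}\label{lem-exact}
There is a constant $c_0>0$ such that the following holds under $P_n$.
\begin{itemize}
\item[(a)] $P_n(\diam\Gamma\ge s)\le K\exp(-s^2/(Kn))$ for $s\ge0$.
\item[(b)] $P_n(\diam\Gamma\le s)\le K(1+s)/\sqrt n$ for $s\ge0$.
\item[(c)] With probability at least $9/10$, all $Z\subset\Gamma$ satisfy
\[
\capa Z\ge c_0(\abs Z/n)^2\sqrt n .
\]
\item[(d)] For each finite set $Y$, with probability at least $9/10$, all
$Z\subset\Gamma$ satisfy
\[
\vol\,(Y+Z)^1\ge c_0(\abs Z/n)^2\,n\capa Y .
\]
\item[(e)] For each $\delta>0$ there is a $\theta>0$ such that for large $n$,
with probability at least $9/10$, the heights span at least $c_0\sqrt n$, and
at least $\theta n$ of them lie within $\delta\sqrt n$ of each of the two
extreme heights.
\end{itemize}
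\end{lem}

\begin{proof}
Part (a) follows from the first two results, applied to the three coordinate
directions. By the second result and Hoeffding's inequality, with probability
tending to one every $H_i$ differs from half the graph distance between $1$
and $i$ by at most $n^{1/3}$. A Brownian excursion has a positive maximum,
and by continuity it spends a positive time near its maximum and near its
minimum. So the third result gives (e).

Let $\mu$ be the uniform distribution on $\Gamma$. For the other parts we
show that
\begin{equation}\label{fourier}
E_n\abs{\hat\mu(\xi)}^2\le\frac Kn\bigl(1+\abs\xi^{-2}\bigr).
\end{equation}
Choose two vertices of $T_n$ independently and uniformly. By Cayley's formula
for forests, the path between them has $m$ edges with probability
$(m+1)\pi_m/n$, where $\pi_m\deff\prod_{i=1}^m(1-i/n)$. The root may be taken
uniform as well, and by symmetry it is then equally likely to lie in each of
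the $m+1$ trees hanging from the path. With
$\varphi\deff\int_0^1\mathrm{e}^{\mathrm{i}\abs\xi s}ds$, rotation invariance
and the first result give
\[
E_n\abs{\hat\mu(\xi)}^2=\frac1n\sum_{a,b\ge0}\pi_{a+b}\,
\varphi^a\bar\varphi^{\,b}.
\]
For $\abs\xi\ge1$ we have $\abs\varphi\le2\sin(1/2)<1$, and the sum is
bounded. For $0<\abs\xi\le1$ it equals
$\sum_m\pi_m\im(\varphi^{m+1})/\im\varphi$. Since $\pi_m$ decreases,
summation by parts bounds this by $2/(\abs{1-\varphi}\im\varphi)$. Now
$\abs{1-\varphi}\ge\im\varphi\ge\abs\xi/3$, which proves \eqref{fourier}.

Let $x,y$ be independent with law $\mu$. We average \eqref{fourier} over a
centred Gaussian $\xi$ with covariance $s^{-2}$ times the identity, and find
that $\abs{x-y}\le s$ has probability at most $K(1+s^2)/n$. Hence
\[
E_nI(\mu)\le\int_0^\infty
\min\Bigl(1,\frac{K(1+s^2)}n\Bigr)\frac{ds}{(1+s)^2}\le\frac K{\sqrt n}.
\]
Since $I(\mu)\ge1/(1+\diam\Gamma)$ and $\capa Z\ge(\abs Z/n)^2/I(\mu)$,
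Markov's inequality gives (b) and (c).

Finally let $\mu_Y$ attain the capacity of $Y$, let $\kappa$ be the uniform
probability density on $\BB(1)$, and put $g\deff\mu_Y*\mu*\kappa$. The
function with Fourier transform $\abs{\hat\kappa(\xi)}^2(1+\abs\xi^{-2})$ is
the sum of $\kappa*\kappa$ and its Newtonian potential, and is at most
$K/(1+\abs x)$. So Plancherel's theorem and \eqref{fourier} yield
\[
E_n\norm g_2^2\le\frac Kn\,I(\mu_Y)=\frac K{n\capa Y}.
\]
The integral of $g$ over $(Y+Z)^1$ is at least $\abs Z/n$. By the
Cauchy--Schwarz inequality,
$\vol\,(Y+Z)^1\ge(\abs Z/n)^2/\norm g_2^2$, and (d) follows from Markov's
inequality.
\end{proof}

\section{Two Facts on Sums of Paths}\label{app-geo}

The second of the following two facts is a well known degree argument. We
include both proofs since they are short.

\begin{lem}\label{lem-geo}
\begin{itemize}
\item[(a)] For any two polymers, $[A]\pm[C]\subset(A\pm C)^1$.
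\item[(b)] Let $f,g:[0,1]\to\R^3$ be continuous, with $u=f(1)-f(0)$ and
$u'=g(1)-g(0)$. The projection of $f([0,1])\pm g([0,1])$ along a unit vector
$e$ has area at least $\abs{\det(e,u,u')}$.
\end{itemize}
\end{lem}

\begin{proof}
It suffices to treat the sign $+$.

(a) Points $x\in[A]$ and $y\in[C]$ lie within distance $1/2$ of monomers
$a\in A$ and $b\in C$. Thus $\abs{x+y-(a+b)}\le1$. Equality requires that $x$
and $y$ are midpoints of bonds and that $x-a=y-b$. In that case we replace
$b$ by the other end of its bond, and the distance becomes zero.

(b) Let a bar denote the projection to $e^\perp$. We may assume that $\bar u$
and $\bar u'$ are linearly independent. The map
$(s,t)\mapsto\bar f(s)+\bar g(t)$ induces a continuous map from the torus
$\R^2/\Z^2$ to the torus $e^\perp/(\Z\bar u+\Z\bar u')$. It is homotopic to
the homeomorphism $(s,t)\mapsto s\bar u+t\bar u'$, so it has degree $\pm1$
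and is onto. The second torus has area $\abs{\det(e,u,u')}$, and passing to
the quotient does not increase area.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ADJ}
L. Addario-Berry, L. Devroye and S. Janson,
\emph{Sub-Gaussian tail bounds for the width and height of conditioned
Galton--Watson trees}, Ann. Probab. \textbf{41} (2013), 1072--1087.

\bibitem{AB}
M. Aizenman and A. Burchard,
\emph{H\"older regularity and dimension bounds for random curves},
Duke Math. J. \textbf{99} (1999), 419--453.

\bibitem{Al}
D. Aldous, \emph{The continuum random tree III},
Ann. Probab. \textbf{21} (1993), 248--289.

\bibitem{BIa}
D. C. Brydges and J. Z. Imbrie,
\emph{Branched polymers and dimensional reduction},
Ann. of Math. \textbf{158} (2003), 1019--1039.

\bibitem{BIb}
D. C. Brydges and J. Z. Imbrie,
\emph{Dimensional reduction formulas for branched polymer correlation
functions}, J. Stat. Phys. \textbf{110} (2003), 503--518.

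\bibitem{GGS}
A. M. Gutin, A. Yu. Grosberg and E. I. Shakhnovich,
\emph{Polymers with annealed and quenched branchings belong to different
universality classes}, Macromolecules \textbf{26} (1993), 1293--1295.

\bibitem{HDMSW}
S. Havlin, Z. V. Djordjevic, I. Majid, H. E. Stanley and G. H. Weiss,
\emph{Relation between dynamic transport properties and static topological
structure for the lattice-animal model of branched polymers},
Phys. Rev. Lett. \textbf{53} (1984), 178--181.

\bibitem{JM}
E. J. Janse van Rensburg and N. Madras,
\emph{A nonlocal Monte Carlo algorithm for lattice trees},
J. Phys. A \textbf{25} (1992), 303--333.

\bibitem{KW}
R. Kenyon and P. Winkler, \emph{Branched polymers},
Amer. Math. Monthly \textbf{116} (2009), 612--628; preprint arXiv:0709.2325.

\bibitem{Ke}
H. Kesten, \emph{On the number of self-avoiding walks},
J. Math. Phys. \textbf{4} (1963), 960--969.

\bibitem{LG}
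J.-F. Le Gall, \emph{Random trees and applications},
Probab. Surv. \textbf{2} (2005), 245--311.

\bibitem{PS}
G. Parisi and N. Sourlas,
\emph{Critical behavior of branched polymers and the Lee--Yang edge
singularity}, Phys. Rev. Lett. \textbf{46} (1981), 871--874.

\end{thebibliography}
\end{document}
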